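\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}

\title{The percolation two-point function is monotone\\ in high dimensions up to criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider Bernoulli-$p$ bond percolation on $\Z^d$. It is conjectured that the probability $\tau_p(x)$ that $x$ is connected to the origin decreases in each $|x_i|$. We prove this conjecture when $d$ is sufficiently large, for every $x$ and every $0<p\leqslant p_c$, including the critical point. We also prove it for every $d\geqslant 3$ when $1-d^{-C/d}\leqslant p<1$, where $C$ is a universal constant. In both regimes we obtain strict inequalities, for diagonal as well as coordinate reflections.
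\end{abstract}

\section{Introduction}

In \textbf{Bernoulli bond percolation} on $\Z^d$, each nearest-neighbour edge is \textbf{open} with probability $p$ and \textbf{closed} otherwise, independently of the other edges. The \textbf{two-point function} $\tau_p(x)=\P_p(0\leftrightarrow x)$ is the probability that an open path joins $0$ to $x$, and the \textbf{critical probability} $p_c$ is the threshold for the existence of an infinite open cluster. We refer to \cite{Grimmett,HvdH} for background.

For the Ising model, the inequalities of Messager and Miracle-Sol\'e \cite{MMS} show that correlations decrease as a point moves away from the origin. They are a standard way of turning averaged estimates into pointwise ones. Their percolation analogue is an old problem; see \cite{LPS} and \cite[Conjecture 1]{KR}.

\begin{conjecture}[Spatial monotonicity]\label{conj}
Let $d\geqslant 2$ and $p\in[0,1]$. Then $\tau_p(x)$ is a non-increasing function of $|x_i|$ for each $i$.
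\end{conjecture}

This problem motivates the work of Hutchcroft, Nizi\'c-Nikolac, and Kent \cite{HNK} on Kasteleyn's bunkbed conjecture, which they proved for each finite graph when $p$ is close enough to $1$. The bunkbed conjecture, with conditioning on the vertical edges, would have implied Conjecture~\ref{conj}, but Gladkov, Pak, and Zimin \cite{GPZ} disproved it, building on an example of Hollom. Campos and de Lima \cite{CdL} have also shown that connection probabilities need not decrease with distance on transitive graphs. On $\Z^d$, the closest positive result that we know is due to de Lima, Procacci, and Sanchis \cite{LPS}. They proved monotonicity \emph{along a coordinate axis} for $\tau_p$ when $p$ is near $0$, and for the \emph{truncated} two-point function when $p$ is near $1$. In high dimensions there are precise asymptotic estimates at and below $p_c$ \cite{Hara,LS}, but their error terms are not designed to compare neighbouring points.

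We prove Conjecture~\ref{conj} in high dimensions throughout the subcritical phase and at criticality. Say that $\tau_p$ is \textbf{strictly monotone} if
\[
\tau_p(x)>\tau_p(x+\alpha)\qquad\text{whenever }\alpha\in\{e_1,\,e_1-e_2\}\text{ and }\alpha\cdot x\geqslant 0 .
\]
By symmetry, the case $\alpha=e_1$ is the strict form of Conjecture~\ref{conj}. The two cases together give $\tau_p(x)\leqslant\tau_p(y)$ whenever $\|y\|_1\leqslant\|x\|_\infty$, which bounds $\tau_p(x)$ by its average over a ball. They also give the bunkbed inequality for the mirror symmetries of the lattice: if $u$ and $v$ lie strictly on one side of a mirror and $v'$ is the image of $v$, then $\P_p(u\leftrightarrow v)>\P_p(u\leftrightarrow v')$.

\begin{theorem}\label{thm:main}
There exists $d_0$ such that $\tau_p$ is strictly monotone for every $d\geqslant d_0$ and every $0<p\leqslant p_c$.
\end{theorem}

The same method treats the $p\uparrow1$ limit in every dimension $d\geqslant 3$, uniformly in $x$.

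\begin{theorem}\label{thm:dense}
There exists $C_*$ such that $\tau_p$ is strictly monotone for every $d\geqslant 3$ and every $1-d^{-C_*/d}\leqslant p<1$.
\end{theorem}

Thus, for large $d$, Conjecture~\ref{conj} holds for all $p$ outside the window $p_c<p<C_*(\log d)/d$. We do not settle it in that window, or near criticality in low dimensions. The constants $d_0$ and $C_*$ are large, and we do not compute them.

\subsection{Analysis of an example}\label{subsec:example}

We first treat simple random walk, which lets us introduce some notation and explain the difficulty. Fix $\alpha\in\{e_1,e_1-e_2\}$ for the rest of the paper. Let $\sigma$ be the orthogonal reflection sending $\alpha$ to $-\alpha$, let $\rho x=\sigma x-\alpha$, and let $\Hs=\{x\in\Z^d:\alpha\cdot x\geqslant 0\}$. Call $f$ \textbf{even} if $f\circ\sigma=f$ and \textbf{odd} if $f\circ\rho=-f$. If $f$ is even then the functions
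\[
\nabla f(x)=f(x)-f(x+\alpha),\qquad Mf(x)=(\alpha\cdot x)f(x)+(\alpha\cdot(x+\alpha))f(x+\alpha)
\]
are odd. We have $\nabla(f*g)=f*\nabla g$ and $M(f*g)=Mf*g+f*Mg$. (We apply $M$ only to functions with a finite first moment.) Let $\C$ be the cone of even summable functions with $\nabla f\geqslant0$ on $\Hs$, and write $f\preceq g$ if $g-f\in\C$. Elements of $\C$ are non-negative, and on each line $x+\Z\alpha$ they are non-increasing in the distance from the mirror of $\sigma$. The following is a form of the classical fact that convolution preserves symmetric unimodality.

\begin{lemma}\label{lem:cone}
If $F\in\C$ and $u$ is bounded, odd, and non-negative on $\Hs$, then so is $F*u$. In particular, $\C$ is closed under convolution.
\end{lemma}

\begin{proof}
For $x\in\Hs$ we have $F*u(x)=\sum_{y\in\Hs}[F(x-y)-F(x-\rho y)]u(y)$. The points $x-y$ and $x-\rho y$ lie on the same line, and $|\alpha\cdot(x-y)|\leqslant\alpha\cdot(x-\rho y)$, so each bracket is non-negative.
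\end{proof}

Let $\delta$ be the indicator of the origin and let $D$ be the uniform distribution on its $2d$ neighbours. Negative powers will denote convolution inverses. Inspecting these $2d+1$ points shows that, for $0\leqslant\mu\leqslant2$,
\begin{equation}\label{eq:D}
\delta+\mu D\in\C\qquad\text{and}\qquad 0\leqslant\mu\,MD\leqslant\nabla(\delta+\mu D)\text{ on }\Hs .
\end{equation}
For $0<\mu<1$ the Green function $G_\mu=(\delta-\mu D)^{-1}$ can be written as
\[
G_\mu=\frac1{1+\mu}\sum_{n\geqslant0}\Big(\frac{\mu}{1+\mu}\Big)^n(\delta+D)^{*n},
\]
so that $G_\mu\in\C$. Moreover $\nabla G_\mu>0$ on $\Hs$. Indeed, $\nabla\delta(0)=1$, the set $\Hs$ is connected, and for $F=\delta+D$ the bracket in the proof of Lemma~\ref{lem:cone} is positive when $x$ and $y$ are adjacent.

The lace expansion writes $\tau_p$ as a perturbation of $G_\mu$ by a signed kernel that is small in $\ell^1$. This alone says nothing about monotonicity. For example, let $h=\delta+\eps\mathbf 1_{\{\pm ne_1\}}$. Then
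\[
h*G_\mu(ne_1)-h*G_\mu((n-1)e_1)\longrightarrow\eps\,[G_\mu(0)-G_\mu(e_1)]>0\qquad\text{as }n\to\infty,
\]
however small $\eps>0$ is. We must therefore compare the perturbation pointwise with the \emph{gradient} of $\tau_p$, at all scales and uniformly up to $p_c$. We will do so by bounding it in terms of two-point functions at smaller values of $p$, which are monotone by induction. Stepping towards $p_c$ on the scale set by the susceptibility is an idea also used, for other purposes, in \cite{BR,DMPS}.

\section{Proof of the main result}

We use the parameter $\lambda=2dp$ in this section, and write $\tau_\lambda$, $\lambda_c=2dp_c$, and $\chi_\lambda=\sum_x\tau_\lambda(x)$. The letter $C$ denotes constants that do not depend on $d$ or $p$. Theorem~\ref{thm:main} follows from a stronger statement, which also compares different values of $p$.

\begin{theorem}\label{thm:mainprime}
If $d$ is sufficiently large, then $0<\mu\nabla\tau_\mu\leqslant\nu\nabla\tau_\nu$ on $\Hs$ whenever $0<\mu\leqslant\nu\leqslant\lambda_c$.
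\end{theorem}

\subsection{A norm adapted to monotonicity}

Let $U\in\C$ be non-zero. For odd $u$ we define
\[
\|u\|_U=\inf\big\{K:\text{there exists }F\in\C\text{ with }|u|\leqslant\nabla F\text{ on }\Hs\text{ and }F*U\preceq KU\big\}.
\]
For even summable $f$ we put $\|f\|_U=\|\nabla f\|_U$ and $[f]_U=\|f\|_U+\|Mf\|_U$. These quantities are countably subadditive, and $[\delta]_U=1$.

\begin{lemma}\label{lem:norm}
Let $f,g$ be even and summable, let $u$ be odd, and let $F,V\in\C$.
\begin{enumerate}
\item[(a)] If $\|f\|_U\leqslant K$, then $-KU\preceq f*U\preceq KU$ and $\|f\|_1\leqslant K$.
\item[(b)] We have $\|f*u\|_U\leqslant\|f\|_U\|u\|_U$. Hence $\|f*g\|_U\leqslant\|f\|_U\|g\|_U$ and $[f*g]_U\leqslant[f]_U[g]_U$.
\item[(c)] If $V\neq0$, then $\|\cdot\|_{U*V}\leqslant\|\cdot\|_U$.
\item[(d)] If $|f|\leqslant F$ pointwise, then $\|f\|_U\leqslant2[F]_U$. If $|(\alpha\cdot x)f(x)|\leqslant F(x)$ for all $x$, then $\|Mf\|_U\leqslant2[F]_U$.
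\item[(e)] If $f\geqslant0$ and $f=U+f*V$, then $f\in U*(\delta+\C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The condition $|\nabla f|\leqslant\nabla F$ on $\Hs$ says that $F\pm f\in\C$. With Lemma~\ref{lem:cone} this gives (a) and (c). If also $|u|\leqslant\nabla F'$ on $\Hs$, then
\[
2\big(\nabla(F*F')\pm f*u\big)=(F+f)*(\nabla F'\pm u)+(F-f)*(\nabla F'\mp u)\geqslant0\quad\text{on }\Hs,
\]
which gives (b). In (d), the function to be bounded is at most
\[
F(x)+F(x+\alpha)=\nabla F(x)+2F(x+\alpha)\leqslant\nabla F(x)+2MF(x)
\]
in absolute value at $x\in\Hs$. In (e), summing the identity over $\Z^d$ shows that $\|V\|_1<1$, so that $f=U*\sum_{n\geqslant0}V^{*n}$.
\end{proof}

For $0<\mu<\nu<1$ we have the identities
\[
\nu G_\nu-\mu G_\mu=(\nu-\mu)G_\mu*G_\nu,\qquad MG_\mu=G_\mu*G_\mu*\mu MD,\qquad(\delta+\nu D)*G_\nu=2G_\nu-\delta .
\]
Together with \eqref{eq:D} they give
\begin{equation}\label{eq:RW}
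\|G_\mu\|_{G_\nu}\leqslant\frac{\nu}{\nu-\mu}\qquad\text{and}\qquad\|MG_\mu\|_{G_\nu}\leqslant2\|G_\mu\|_{G_\nu}^2 .
\end{equation}
The next lemma gives a sense in which small perturbations of $G_\nu$ do stay monotone.

\begin{lemma}\label{lem:perturb}
Let $T\geqslant0$ and $h$ be even and summable, with $h$ invertible and $T=h+\lambda D*h*T$. If $0<\nu<\lambda<1$ and $\|h^{-1}-\delta\|_{G_\nu}\leqslant\lambda/\nu-1$, then $\lambda T\in\nu G_\nu*(\delta+\C)$. In particular $T\in\C$ and $\nabla T>0$ on $\Hs$.
\end{lemma}

\begin{proof}
We have $(\lambda T)^{-1}=\lambda^{-1}h^{-1}-D=(\nu G_\nu)^{-1}-E$, where $\lambda E=(\lambda/\nu-1)\delta-(h^{-1}-\delta)$. Thus $\lambda T=\nu G_\nu+\lambda T*(\nu G_\nu*E)$. Now $G_\nu*E\in\C$ by Lemma~\ref{lem:norm}(a), and Lemma~\ref{lem:norm}(e) applies.
\end{proof}

\subsection{A pointwise bound on the lace expansion}

We recall what we need from Hara and Slade \cite{HS}; see also \cite[Chapters 6--8]{HvdH}. Say that $v$ is connected to $u$ \textbf{through} a set $A$ if $v\leftrightarrow u$ and every open path from $v$ to $u$ has a vertex in $A$. Let $E'(v,u;A)$ be the event that this holds and that there is no pivotal edge $(u',v')$ for the connection from $v$ to $u$ with $v$ connected to $u'$ through $A$.

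Take independent configurations $\omega_0,\dots,\omega_N$ and directed edges $b_j=(u_j,v_j)$ for $0\leqslant j<N$, and put $v_{-1}=0$ and $u_N=x$. Let $\tilde C_j$ be the cluster of $v_{j-1}$ in $\omega_j$ after $b_j$ has been closed. Let $\mathcal E$ be the event that $0$ and $u_0$ are equal or are joined by two edge-disjoint open paths in $\omega_0$, and that $E'(v_{j-1},u_j;\tilde C_{j-1})$ holds in $\omega_j$ for $1\leqslant j\leqslant N$. Define
\[
\Pi_\lambda^{(N)}(x)=\sum_{b_0,\dots,b_{N-1}}p^N\,\P_p(\mathcal E)-\mathbf 1[N=0]\delta(x),\qquad \Pi_\lambda=\sum_{N\geqslant0}(-1)^N\Pi^{(N)}_\lambda,\qquad h_\lambda=\delta+\Pi_\lambda .
\]
For all large $d$ we have $1\leqslant\lambda_c\leqslant2$. Moreover, for $\lambda<\lambda_c$ the series converges in $\ell^1$ and
\begin{equation}\label{eq:HS}
\tau_\lambda=h_\lambda+\lambda D*h_\lambda*\tau_\lambda,\qquad|\hat\tau_\lambda(k)|\leqslant\frac{C}{1-\hat D(k)} .
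\end{equation}
The mean of $(1-\hat D)^{-2m}$ over the torus is bounded uniformly in $d>4m$, as one sees by applying Jensen's inequality to the average over sets of $4m+1$ coordinates. Fourier inversion and Cauchy--Schwarz therefore give
\begin{equation}\label{eq:polygon}
\|D*\tau_\lambda^{*m}\|_\infty\leqslant C_m\,d^{-1/2}\qquad\text{for $\lambda<\lambda_c$ and all large $d>4m$.}
\end{equation}

The following estimate is the main step of the proof. Its point is that the right-hand side involves only parameters strictly below $\lambda$, with weights that do not deteriorate as $\lambda\uparrow\lambda_c$.

\begin{lemma}\label{lem:key}
There is a universal constant $\kappa>0$ with the following property. For $\lambda<\lambda_c$ put
\[
\lambda(i)=\lambda\exp\big(-2^{-i}-\kappa/\chi_\lambda\big),\qquad W_\lambda=\sum_{i\geqslant0}16^{-i}\tau_{\lambda(i)} .
\]
For each $\eps>0$, if $d$ is sufficiently large then
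\[
\max\Big\{|\Pi_\nu(x)|,\ \|x\|_1|\Pi_\nu(x)|,\ \frac{|\Pi_\nu(x)-\Pi_\mu(x)|}{\log(\nu/\mu)}\Big\}\leqslant\sum_{r\geqslant0}\eps^{r+1}W_\lambda^{*r}(x)
\]
for all $x\in\Z^d$ and all $0<\mu<\nu\leqslant\lambda<\lambda_c$.
\end{lemma}

\begin{proof}
We bound $\Pi^{(N)}$ and $p\,\partial_p\Pi^{(N)}$ by diagrams, and then estimate all the diagrams at once. The derivative is taken with the configurations and the edges $b_j$ restricted to a finite box. The bounds will not depend on the box, so we may integrate them from $\mu$ to $\nu$ and then let the box grow, using dominated convergence.

\emph{Step 1: Diagrams.} Suppose that $\mathcal E$ holds. For $j\geqslant1$, let $t_j$ be the far endpoint of the last pivotal edge for $v_{j-1}\leftrightarrow u_j$ in $\omega_j$, or $v_{j-1}$ if there is none. By the definition of $E'$ and Menger's theorem, $\omega_j$ contains three edge-disjoint open paths: one from $v_{j-1}$ to $t_j$, and two from $t_j$ to $u_j$, one of which visits a vertex $z_j\in\tilde C_{j-1}$. In $\omega_0$ we have two edge-disjoint paths from $0$ to $u_0$. For each $j<N$, add an $\omega_j$-open path from $z_{j+1}$, stopped when it first meets the paths already chosen in $\omega_j$.

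Cut these self-avoiding paths at the named points and the attachment points, and call the pieces in $\omega_j$ the \textbf{lines of level $j$}. Regard each $b_j$ as a further line. The lines form a connected abstract multigraph, in which we ignore any other intersections. Each line lies on a cycle contained in two consecutive levels and the edge between them (in level $0$ if $N=0$). Indeed, the path from $v_{j-1}$ to $t_j$, the edge $b_{j-1}$, and the level-$(j-1)$ path from $z_j$ all lie on one such cycle.

For the derivative, the factor $p^N$ contributes $N$ times the undifferentiated sum. Russo's formula, which applies with absolute values to non-monotone events, gives
\[
|p\,\partial_p\P_p(\mathcal E)|\leqslant\sum_{j}\sum_e\P_p(e\text{ is open in $\omega_j$ and pivotal for }\mathcal E).
\]
Consider such an edge $e$. The lines described above are present, since $\mathcal E$ holds for one of the two states of $e$. The event $E'(v,u;A)$ is determined by the family of open self-avoiding paths from $v$ to $u$ and the intersection of $A$ with those paths. The event required of $\omega_0$ is determined by the corresponding family as well. It follows that $e$ lies on an $\omega_j$-open self-avoiding path from $v_{j-1}$ to a vertex $y$, where either $y=u_j$ or $y$ lies on an $\omega_{j+1}$-open path from $v_j$ to $u_{j+1}$.

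If $e$ belongs to a line of level $j$, cut that line at the endpoints of $e$. Otherwise, follow the path from $e$ in both directions until it meets level $j$. If $y$ is reached first, continue in $\omega_{j+1}$ towards $v_j$ until meeting level $j+1$. This adds at most four lines, one of which is $e$, and they again lie on a cycle within two consecutive levels.

In every case we contract the lines of length zero and call the result a \textbf{diagram}. Its lines of any one level are edge-disjoint, and the positions of its vertices determine the edges $b_j$ and $e$. There are at most $C^{N+1}$ abstract diagrams, and each has the following properties for a universal constant $C_0$.
\begin{enumerate}
\item[(i)] It is connected, has at most $C_0(N+1)$ lines, and has distinguished vertices placed at $0$ and $x$.
\item[(ii)] One can choose a cycle through each line so that each chosen cycle has at most $C_0$ lines and each line belongs to at most $C_0$ chosen cycles.
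\item[(iii)] Its cycle space has dimension at least $(N+1)/3$.
\end{enumerate}
For (iii), use the disjoint cycles through $b_0,b_2,b_4,\dots$ when $N\geqslant1$. When $N=0$ only $x\neq0$ contributes, and there is a cycle.

\emph{Step 2: Bounds on one line.} The presence of a diagram is an increasing event, so we may work at the parameter $\lambda$. Write $\tau=\tau_\lambda$ and $\chi=\chi_\lambda$. A line has \textbf{scale} $i$ if its length lies in $[2^i,2^{i+1})$. Let $\tau^{[i]}(y)$ be the probability that there is an open self-avoiding path of scale $i$ from $0$ to $y$, so that $\tau^{[0]}=\lambda D$. By independence and the BK inequality, a diagram with given scales and vertex positions has weight at most the product of $\tau^{[i]}$ over its lines.

We use two bounds on $\tau^{[i]}$. Thinning the configuration from $\lambda$ to $\lambda(i)$ preserves a given path of scale $i$ with probability at least $(\lambda(i)/\lambda)^{2^{i+1}}$. Hence
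\begin{equation}\label{eq:kept}
\tau^{[i]}\leqslant e^2\exp(2\kappa2^i/\chi)\,\tau_{\lambda(i)} .
\end{equation}
Secondly, for each fixed $k\geqslant1$ there are symmetric probability measures $\zeta_i$ on $\Z^d$ such that
\begin{equation}\label{eq:free}
\tau^{[i]}\leqslant C_k\,2^{-ki}\exp\big(-2^i/(40\chi)\big)\;D*\tau^{*(k+1)}*\zeta_i .
\end{equation}
To prove this, put $n=2^i$. Marking $K\leqslant n$ edges of the path and applying BK gives
\[
\binom nK\tau^{[i]}\leqslant\tau*(\lambda D*\tau)^{*K}.
\]
If $n<2k$ we take $K=1$ and use $\tau\geqslant\delta$. Otherwise take $K=k+m$ with $m=\lfloor n/(40\chi)\rfloor$, and put $\zeta_i=D^{*(K-1)}*(\tau/\chi)^{*m}$. Since $\binom nK\geqslant(n/K)^K$ and $\lambda\leqslant2$, the resulting prefactor is at most
\[
(2K/n)^k(2K\chi/n)^m\leqslant(2e)^kn^{-k}(k+m)^k20^{-m}\leqslant C_kn^{-k}e^{-m},
\]
which proves \eqref{eq:free}. We now fix $k=6(C_0+1)$ and $\kappa=1/(80C_0)$.

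\emph{Step 3: Summing a diagram.} Fix a diagram and the scales of its lines. Order the lines by scale, breaking ties arbitrarily, and take the minimal spanning tree. Call a line \textbf{kept} if it lies on the tree path between the distinguished vertices, and \textbf{free} otherwise. We apply \eqref{eq:kept} to the kept lines and \eqref{eq:free} to the free lines.

The largest line of a cycle is never in the minimal spanning tree. By (ii), we can therefore assign each kept line to a free line of at least the same scale, with at most $C_0$ lines assigned to any one free line. By our choice of $k$ and $\kappa$, the decay in \eqref{eq:free} cancels the exponential in \eqref{eq:kept} for all the assigned lines. It also leaves a factor $2^{-6i}$ for every line of the diagram, where $i$ is the scale of that line. Moreover $\max(1,\|x\|_1)$ is at most the product of $2^{i+1}$ over the kept lines.

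After multiplying by $\max(1,\|x\|_1)$, we may thus give a kept line the weight $C16^{-i}\tau_{\lambda(i)}$ and a free line the weight $C2^{-6i}D*\tau^{*(k+1)}*\zeta_i$. There are at most $C^{N+1}$ possible kept paths. For each of them we now sum freely over the scales, so that each kept line has weight $CW_\lambda$.

Next, build the diagram from the kept path by adding ears. At each step, take an unused line incident to the part already built, and follow its chosen cycle until it returns to that part. Each ear has at most $C_0$ lines, and by (iii) there are at least $(N+1)/3$ ears. Sum over the positions of their internal vertices, starting with the last ear. Each ear contributes at most
\[
C\|D*\tau^{*C_0(k+1)}\|_\infty\leqslant Cd^{-1/2}
\]
by \eqref{eq:polygon}, wherever its endpoints are. Summing over the remaining vertices gives $W_\lambda^{*r}(x)$, where $r$ is the number of kept lines.

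For large $d$, the terms of order $N$ therefore contribute at most
\[
(Cd^{-1/6})^{N+1}\sum_{r\leqslant C_0(N+1)}W_\lambda^{*r}(x)
\]
to each of the three quantities in the statement. Summing over $N$ proves the lemma.
\end{proof}

\subsection{The induction}

For $\lambda<\lambda_c$ and non-zero $U\in\C$, let $\mathbf B(\lambda,U)$ be the statement that
\[
\|\Pi_\nu\|_U\leqslant\tfrac1{10},\qquad\|M\Pi_\nu\|_U\leqslant\tfrac1{10},\qquad\|\Pi_\nu-\Pi_\mu\|_U\leqslant\tfrac1{10}\log(\nu/\mu)\qquad\text{for all }0<\mu<\nu\leqslant\lambda .
\]
Suppose that $W_\lambda\leqslant W$ pointwise for some $W\in\C$ with $[W]_U\leqslant1/(2\eps)$. Then $F=\sum_r\eps^{r+1}W^{*r}$ belongs to $\C$ and has $[F]_U\leqslant2\eps$. Lemmas~\ref{lem:key} and~\ref{lem:norm}(d) then give
\begin{equation}\label{eq:B}
\mathbf B(\lambda,U),\text{ with the constant $\tfrac1{10}$ replaced by $4\eps$.}
\end{equation}
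We take $\eps\leqslant1/140$ to be a sufficiently small constant, depending only on $\kappa$, and then take $d$ large. Call $\lambda$ \textbf{good} if $\tau_\mu\in\C$ for all $0<\mu\leqslant\lambda$ and $\mathbf B(\lambda,\tau_\lambda)$ holds.

\begin{lemma}\label{lem:base}
Every $\lambda\in(0,1/2]$ is good and satisfies $\nabla\tau_\lambda>0$ on $\Hs$.
\end{lemma}

\begin{proof}
For $\mu<1$ we have $\tau_\mu\leqslant G_\mu$. Hence $\chi_\lambda\leqslant2$ and $W_\lambda\leqslant W:=2G_{\lambda e^{-\kappa/2}}$. Put $\nu=\lambda e^{-\kappa/4}$. By \eqref{eq:RW}, $[W]_{G_\nu}$ is bounded in terms of $\kappa$ alone, so \eqref{eq:B} holds with $U=G_\nu$. In particular,
\[
\|h_\lambda^{-1}-\delta\|_{G_\nu}\leqslant\frac{4\eps}{1-4\eps}\leqslant\frac\kappa4\leqslant\frac\lambda\nu-1 .
\]
Lemma~\ref{lem:perturb} gives $\lambda\tau_\lambda\in\nu G_\nu*(\delta+\C)$. The claims now follow from Lemma~\ref{lem:norm}(c).
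\end{proof}

To compare different parameters, put $g_\lambda=\lambda\tau_\lambda$. Under $\mathbf B(\lambda,U)$, each $h_\nu$ with $\nu\leqslant\lambda$ is invertible, and \eqref{eq:HS} gives $g_\nu^{-1}=\nu^{-1}h_\nu^{-1}-D$. For $\mu<\nu\leqslant\lambda$ we obtain
\begin{equation}\label{eq:resolvent}
g_\nu-g_\mu=\Big(\frac1\mu-\frac1\nu\Big)g_\mu*g_\nu*(\delta+R),\qquad R=h_\mu^{-1}-\delta+\frac{\mu}{\nu-\mu}\,h_\mu^{-1}*h_\nu^{-1}*(\Pi_\nu-\Pi_\mu).
\end{equation}
Here $\|R\|_U\leqslant\frac19+\frac{10}{81}<\frac12$, so that $(\delta+R)*U\succeq\frac12U$.

\begin{lemma}\label{lem:absorb}
If $\lambda$ is good and $0<\mu<\lambda$, then
\[
g_\mu\preceq g_\lambda,\qquad\|\tau_\mu\|_{\tau_\lambda}\leqslant\frac{2}{1-\mu/\lambda},\qquad\text{and}\qquad\|M\tau_\mu\|_{\tau_\lambda}\leqslant3\|\tau_\mu\|_{\tau_\lambda}^2 .
\]
\end{lemma}

\begin{proof}
Taking $\nu=\lambda$ and $U=\tau_\lambda$ in \eqref{eq:resolvent} gives
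\[
g_\lambda\succeq g_\lambda-g_\mu\succeq\tfrac12(1-\mu/\lambda)\,\tau_\mu*g_\lambda\succeq0,
\]
which proves the first two claims. Applying $M$ to the identity $\tau_\mu*(h_\mu^{-1}-\mu D)=\delta$ gives
\[
M\tau_\mu=\tau_\mu*\tau_\mu*\big(h_\mu^{-2}*M\Pi_\mu+\mu MD\big).
\]
The first term in the bracket has norm at most $10/81$. For the second, \eqref{eq:D} gives $0\leqslant\mu MD\leqslant\nabla(\delta+\lambda D)$ on $\Hs$, and
\[
(\delta+\lambda D)*\tau_\lambda=\tau_\lambda+h_\lambda^{-1}*\tau_\lambda-\delta\preceq\tfrac{19}{9}\tau_\lambda .
\]
Its norm is therefore at most $19/9$, and the last claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mainprime}]
Fix $\bar\lambda<\lambda_c$ and put $\eta=\kappa/\chi_{\bar\lambda}$. Suppose that $\lambda<\bar\lambda$ is good, and let $\lambda<\lambda'\leqslant\min(\lambda e^\eta,\bar\lambda)$. We claim that $\lambda'$ is good.

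The choice of $\eta$ ensures that $\lambda'(i)\leqslant\lambda\exp(-2^{-i})$ for every $i$. Thus $W_{\lambda'}\in\C$, and Lemma~\ref{lem:absorb} gives $\|\tau_{\lambda'(i)}\|_{\tau_\lambda}\leqslant2^{i+2}$. Consequently
\[
[W_{\lambda'}]_{\tau_\lambda}\leqslant\sum_{i\geqslant0}16^{-i}\big(2^{i+2}+3\cdot4^{i+2}\big)\leqslant70 .
\]
By \eqref{eq:B}, the statement $\mathbf B(\lambda',\tau_\lambda)$ holds. For $\nu\in(\lambda,\lambda']$, we may now apply \eqref{eq:resolvent} with $\mu=\lambda$ and $U=\tau_\lambda$. It shows that $g_\nu=g_\lambda+g_\nu*V$ for some $V\in\C$. Lemma~\ref{lem:norm}(e) gives $g_\nu\in g_\lambda*(\delta+\C)\subseteq\C$, and Lemma~\ref{lem:norm}(c) gives $\mathbf B(\lambda',\tau_{\lambda'})$. This proves the claim.

Starting from Lemma~\ref{lem:base}, we reach $\bar\lambda$ in finitely many steps. Hence every $\lambda<\lambda_c$ is good. For $\nu<\lambda_c$, the theorem follows from the first claim of Lemma~\ref{lem:absorb} and the strict inequality in Lemma~\ref{lem:base}. Finally, $\tau_\lambda(x)$ is the supremum of the connection probabilities in finite boxes, so it is left-continuous in $\lambda$. Letting $\nu\uparrow\lambda_c$ completes the proof.
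\end{proof}

\section{The $p\uparrow1$ limit}

We now prove Theorem~\ref{thm:dense}. Let $d\geqslant3$ and $0<q=1-p\leqslant d^{-C_*/d}$, and put $w=p/q^2$ and $z=pq^{2d-2}$. For large $C_*$ we have $p\geqslant1/d$ and $2dz<1$. We will derive a convolution equation to which Lemma~\ref{lem:perturb} applies. The derivation follows the ideas of the lace expansion \cite{BS} and of Ornstein--Zernike theory for finite clusters; see for example \cite{CG}.

An \textbf{animal} is a finite, non-empty, connected set $A\subset\Z^d$, viewed as an induced subgraph. Write $\partial A$ for its edge boundary and $\pi(A)$ for the probability that $A$ is the vertex set of a cluster. Put $\psi(A,A')=-1$ if $A$ and $A'$ intersect. Otherwise put $\psi(A,A')=q^{-e}-1$, where $e$ is the number of edges between them. Let $\theta$ be the density of the infinite cluster and let $\tau^f(x)=\P_p(0\leftrightarrow x,\ 0\nleftrightarrow\infty)$. Uniqueness of the infinite cluster and inclusion--exclusion give
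\begin{equation}\label{eq:cov}
\tau_p-\theta^2=2\tau^f+\Gamma,\qquad\Gamma(x)=\sum_{A\ni0,\ A'\ni x}\pi(A)\pi(A')\psi(A,A').
\end{equation}
The \textbf{filling} of an animal is its union with the finite components of its complement. We use the Peierls bound of \cite{LM,BB}: at most $d^{Cm/d}$ animals $S\ni0$ have connected complement and $|\partial S|=m$. In particular, the sums in \eqref{eq:cov} converge absolutely in $\ell^1$.

We cut the animals in \eqref{eq:cov} at their bridges. There are two kinds of piece, which we call \textbf{links}.
\begin{itemize}
\item A \textbf{bead} is a triple $(A,a,b)$ with $a,b\in A$ such that no bridge of $A$ separates $a$ from $b$. Its weight is $\pi(A)$ and its support is $A$.
\item Let $a\in A$, $b\in A'$, and $\psi(A,A')\neq0$. A bridge of $A\cup A'$ separating $a$ from $b$ is \textbf{removable} if both its endpoints are in $A$ and $A'$ lies on the side of $b$, or if both are in $A'$ and $A$ lies on the side of $a$. A \textbf{defect} is such a quadruple $(A,A',a,b)$ with no removable bridge. Its weight is $\pi(A)\pi(A')\psi(A,A')$ and its support is $A\cup A'$.
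\end{itemize}
A \textbf{chain} from $0$ to $x$ is a sequence of $n+1$ links, at most one of them a defect, with $a_0=0$, $b_n=x$, and $b_{i-1}$ adjacent to $a_i$ for each $i$. The $n$ edges $\{b_{i-1},a_i\}$ are its \textbf{joints}. Its weight is $w^n$ times the product of the weights of its links. Two links are \textbf{compatible} if their supports are disjoint and are joined by no edge, other than their joint if they are consecutive. Let $K$ be the indicator that all pairs of links are compatible.

If two disjoint animals $A_1,A_2$ are joined by exactly one edge, then $\pi(A_1\cup A_2)=w\,\pi(A_1)\pi(A_2)$. Cutting at all separating bridges therefore expresses $\tau^f(x)$ as the $K$-weighted sum over chains with no defect. Cutting at all removable bridges expresses $\Gamma(x)$ as the corresponding sum over chains with one defect. Here we use that the removable bridges of the first type form an initial segment of the separating bridges, those of the second type form a disjoint final segment, and cutting them does not change $\psi$.

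For a set $I$ of joints, let $K_I$ be the product of $K$ over the subchains left after cutting at $I$, and put $J=\sum_I(-1)^{|I|}K_I$. Then $|J|\leqslant2^n$, and $J=0$ if for some joint all pairs of links on opposite sides of it are compatible. By M\"obius inversion, $K$ is the sum over $I$ of the product of $J$ over the subchains. Let $\Phi_0(x)$ and $\Phi_1(x)$ be the $J$-weighted sums over chains with no defect and with one defect. We show below that they converge absolutely. Separating the first subchain then gives
\begin{equation}\label{eq:renewal}
\tau^f=\Phi_0+2dwD*\Phi_0*\tau^f,\qquad\Gamma=\Phi_1+2dwD*(\Phi_1*\tau^f+\Phi_0*\Gamma).
\end{equation}

Call a chain \textbf{trivial} if it is a single one-vertex bead, or a single defect in which $A$ and $A'$ are adjacent single vertices. The \textbf{hulls} of a chain are the fillings of the supports of its links, except that a defect with $A\cap A'\neq\emptyset$ has two hulls, namely the fillings of $A$ and of $A'$. The \textbf{cost} of the chain is $m=\sum_S|\partial S|-2n$, where the sum is over its hulls.

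\begin{lemma}\label{lem:cost}
For a non-trivial chain from $0$ to $x$ with $J\neq0$, the excess $X=m-2d-(2d-2)\|x\|_1$ satisfies $X\geqslant\max(d/3,\,m/17)$. If the chain has a defect with $A\cap A'\neq\emptyset$, then $X\geqslant2$.
\end{lemma}

\begin{proof}
Assume by symmetry that all $x_i\geqslant0$, and put $L=\|x\|_1$. The \textbf{height} of a vertex is the sum of its coordinates. Slab $k$ consists of the vertices at heights $k$ and $k+1$ and the edges between them. Write $m=\sum_km_k$, where $m_k$ counts only the boundary edges and joints in slab $k$.

A hull that meets just one height of a slab has $d$ boundary edges in that slab for each of its vertices there. A hull that meets both heights contains two adjacent vertices $a,a'$ of the slab, and has $2d-2$ boundary edges there if it contains no others. We claim that it has at least $3d-4$ if it contains a third vertex $a''$.

To see this, note that for each pair of coordinate directions, the edges of the slab in those directions form disjoint doubly infinite paths covering the slab. Each such path that meets the hull contains at least two boundary edges. The vertices $a,a'$ share a path for $d-1$ pairs of directions, and $a''$ shares a path with $a$ or $a'$ for at most $d-1$ pairs. Each direction belongs to $d-1$ pairs, so the number of boundary edges is at least
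\[
\frac2{d-1}\Big(3\binom d2-2(d-1)\Big)=3d-4 .
\]

If $r\geqslant1$ hulls meet a slab, then at most $r-1$ joints lie in it. We deduce that $m_k=d$ or $m_k\geqslant2d-2$ for every slab that is met, and that $m_k=d$ only if the hulls contain a single vertex of the slab, counted with multiplicity. For $0\leqslant k<L$ the chain crosses slab $k$. In that case $m_k\geqslant3d-4$ unless the slab is \textbf{thin}, meaning that the hulls contain exactly one vertex at each of its two heights, again with multiplicity. A thin slab has $m_k=2d-2$.

The edge crossing a thin slab cannot be a joint, since all pairs of links on opposite sides would be compatible and $J$ would vanish. It is therefore a bridge of the support of some link, separating $a$ from $b$. That link must be a defect, and the bridge is not removable. This forces $A$ and $A'$ to be disjoint, with the bridge as the only edge between them. So there is at most one thin slab.

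Give the slabs $0,\dots,L-1$ the baseline $2d-2$, the slabs $-1$ and $L$ the baseline $d$, and all others the baseline $0$. Then $X$ is the total excess of the $m_k$ over their baselines. Every slab has excess either zero or at least $\max(d-2,m_k/5)$, and the slabs with zero excess have total cost at most $4d$. If all the excesses vanish, the chain is trivial. Otherwise $X\geqslant d-2\geqslant d/3$ and $m\leqslant4d+5X\leqslant17X$. Finally, a vertex of $A\cap A'$ gives positive excess to both slabs containing it.
\end{proof}

Put $\lambda=2dz$. Separating out the trivial chains, we write
\[
\Phi_0=q^{2d}h,\qquad h=\delta+\phi_0,\qquad\Phi_1=q^{2d+1}(\lambda D+\phi_1).
\]

\begin{lemma}\label{lem:phi}
If $C_*$ is sufficiently large and $U=G_{\lambda/2}$, then $\|\phi_0\|_U\leqslant1/10$ and $\|\phi_1\|_U\leqslant1/10$.
\end{lemma}

\begin{proof}
Fix the hulls and the points $a_i,b_i$. The sum of $\pi(A)$ over animals $A\ni a$ with filling $S$ is at most $q^{|\partial S|}$, since these are probabilities of disjoint events on which $\partial S$ is closed. For a defect with $A\cap A'=\emptyset$, the weight is at most the probability that both $A$ and $A'$ are clusters. This event also requires a closed edge inside the hull $S$, so these weights sum to at most $d|S|q^{|\partial S|+1}$. The chains with the given data thus have total absolute weight at most $q^m$, and at most $d|S|q^{m+1}$ if there is a defect with $A\cap A'=\emptyset$.

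Each hull has $|\partial S|\geqslant2d$ and $|S|\leqslant|\partial S|^2$. Hence $n\leqslant Cm/d$ and $\sum_S|\partial S|\leqslant3m/2$. By the Peierls bound, the number of choices of the data with cost $m$ is at most $d^{Cm/d}$, and the factors $2^n$ and $d|S|$ can be absorbed in this bound. Also $(6/p)^{\|x\|_1}\leqslant d^{Cm/d}$. Lemma~\ref{lem:cost} now gives, for $j=0,1$,
\[
\sum_x|\phi_j(x)|(6/z)^{\|x\|_1}\leqslant\sum_{X\geqslant d/3}d^{CX/d}q^{X/2}\leqslant\frac1{20}
\]
when $C_*$ is large. For defects with $A\cap A'\neq\emptyset$ we have used $q^{X-1}\leqslant q^{X/2}$.

Let $Q=2d(\delta+D)\in\C$. Since $(\delta+D)*U\preceq(1+2/\lambda)U$, it follows from \eqref{eq:D} that $[Q]_U\leqslant4d(1+2/\lambda)\leqslant6/z$. As $Q^{*\|x\|_1}(x)\geqslant1$, we have $|\phi_j|\leqslant\sum_x|\phi_j(x)|\,Q^{*\|x\|_1}$ pointwise. The lemma follows from Lemma~\ref{lem:norm}(b) and (d).
\end{proof}

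\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Put $T=q^{-2d}\tau^f$. The first equation in \eqref{eq:renewal} reads $T=h+\lambda D*h*T$. By Lemmas~\ref{lem:phi} and~\ref{lem:perturb}, we have $T\in G_{\lambda/2}*\C$ and $\nabla T>0$ on $\Hs$. Lemma~\ref{lem:norm}(c) then gives $\|\phi_0\|_T,\|\phi_1\|_T\leqslant1/10$.

The second equation in \eqref{eq:renewal} has the solution $\Gamma=\Phi_1*h^{-2}*T*T$. Substituting $\lambda D*T=h^{-1}*T-\delta$ and using \eqref{eq:cov}, we obtain
\[
q^{-2d}(\tau_p-\theta^2)=(2\delta-qh^{-2})*T+q\,(h^{-3}+h^{-2}*\phi_1)*T*T .
\]
We have $\|h^{-2}\|_T\leqslant100/81<3/2$ and $\|h^{-3}+h^{-2}*\phi_1-\delta\|_T<1$. By Lemma~\ref{lem:norm}(a), the first term on the right is $\succeq T/2$ and the second belongs to $\C$. Hence $\nabla\tau_p\geqslant\frac12\nabla\tau^f>0$ on $\Hs$.
\end{proof}

\begin{remark}
The last proof also shows that $\tau^f$ is strictly monotone on all of $\Z^d$ in the range of Theorem~\ref{thm:dense}. The restriction $d\geqslant3$ enters through Lemma~\ref{lem:cost}, where $3d-4$ must exceed $2d-2$. The proof of Theorem~\ref{thm:main} stops at $p_c$ because it uses \eqref{eq:HS} and the finiteness of $\chi_\lambda$.
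\end{remark}

\begin{thebibliography}{99}

\bibitem{BB} P.~Balister and B.~Bollob\'as. Counting regions with bounded surface area. \emph{Comm. Math. Phys.}, 273:305--315, 2007.

\bibitem{BR} A.~Blanc-Renaudie. Markovian renormalisation for percolation in high-dimension: Semi-decidability of mean field behavior. arXiv:2609.20764, 2026.

\bibitem{BS} D.~Brydges and T.~Spencer. Self-avoiding walk in 5 or more dimensions. \emph{Comm. Math. Phys.}, 97:125--148, 1985.

\bibitem{CG} M.~Campanino and M.~Gianfelice. On the Ornstein--Zernike behaviour for the Bernoulli bond percolation on $\Z^d$, $d\geqslant3$, in the supercritical regime. arXiv:1104.1595, 2011.

\bibitem{CdL} A.~M. Campos and B.~N.~B. de~Lima. The probability of connection between two vertices cannot be monotone with the distance for Bernoulli percolation on transitive graphs. arXiv:2601.00291, 2026.

\bibitem{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis, and G.~Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438, 2026.

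\bibitem{GPZ} N.~Gladkov, I.~Pak, and A.~Zimin. The bunkbed conjecture is false. arXiv:2410.02545, 2024.

\bibitem{Grimmett} G.~Grimmett. \emph{Percolation}. Springer, second edition, 1999.

\bibitem{Hara} T.~Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.}, 36:530--593, 2008.

\bibitem{HS} T.~Hara and G.~Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.}, 128:333--391, 1990.

\bibitem{HvdH} M.~Heydenreich and R.~van~der Hofstad. \emph{Progress in High-Dimensional Percolation and Random Graphs}. Springer, 2017.

\bibitem{HNK} T.~Hutchcroft, P.~Nizi\'c-Nikolac, and A.~Kent. The bunkbed conjecture holds in the $p\uparrow1$ limit. arXiv:2110.00282, 2021.

\bibitem{KR} P.~K\"onig and T.~Richthammer. Monotonicity properties for Bernoulli percolation on layered graphs -- a Markov chain approach. arXiv:2207.13173, 2022.

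\bibitem{LM} J.~L. Lebowitz and A.~E. Mazel. Improved Peierls argument for high-dimensional Ising models. \emph{J. Stat. Phys.}, 90:1051--1059, 1998.

\bibitem{LPS} B.~N.~B. de~Lima, A.~Procacci, and R.~Sanchis. A remark on monotonicity in Bernoulli bond percolation. \emph{J. Stat. Phys.}, 160:1244--1248, 2015.

\bibitem{LS} Y.~Liu and G.~Slade. Crossover from subcritical to critical decay: random walk, self-avoiding walk, percolation. arXiv:2605.15545, 2026.

\bibitem{MMS} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.}, 17:245--262, 1977.

\end{thebibliography}

\end{document}
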